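\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rp}{Re}
\DeclareMathOperator{\Ip}{Im}
\newcommand{\head}[1]{\par\vspace{2mm}\textbf{#1}}

\title[Wilson bases and critical sampling]{Wilson bases and critical sampling\\ via real localized frames}
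\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every localized frame in the plane with a real Gram matrix contains a Riesz basis. No periodicity is assumed. For complex Gram matrices the statement fails by the Balian--Low theorem. As a consequence, every Gabor frame for $L^2(\R)$ with a Schwartz window, over an arbitrary set, yields a Wilson Riesz basis by a selection of real and imaginary parts. Furthermore, every space on $\R$ or $\R^2$ with a real, uniformly continuous and localized reproducing kernel has a Shannon-type sampling formula at exactly the critical density. This applies to spaces of variable bandwidth.
\end{abstract}

\maketitle

\section{Introduction}
A critical density tells us how many samples are necessary to recover a function. It does not tell us whether this many samples are enough. For bandlimited functions they are, and the cardinal series reconstructs a function stably and without redundancy. One would like to have such a series for every reasonable model of variable bandwidth.

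Andreolli and Gr\"ochenig \cite{AG} introduced a model that starts from an orthonormal Wilson basis \cite{DJJ} with a real window $g$. Up to constant factors, this basis consists of $\psi_{n,0}(t)=g(t-n)$ and
\begin{equation}\label{eq:wilson}
\psi_{n,l}(t)=\sqrt2\,g(t-n/2)\cdot\begin{cases}\cos 2\pi lt,& n+l\text{ even},\\ \sin 2\pi lt,& n+l\text{ odd},\end{cases}\qquad n\in\Z,\ l\geq1 .
\end{equation}
For a bounded sequence $b:\Z\to\N$, their space $PW_b^2(g,\R)$ is the closed span of the $\psi_{n,l}$ with $l\le b(n)$. They proved that a set of sampling has lower Beurling density at least $1+\overline b$, where $\overline b$ is the lower average of $b$ per unit length. Their sufficient condition requires several times as many samples, although their simulations succeed with much less oversampling.

The basis \eqref{eq:wilson} is itself the answer to a question about redundancy. By the Balian--Low theorem, a Gabor frame with a well-localized window is never a Riesz basis \cite{AFK,GOR}. The Wilson construction takes the real and imaginary parts of the atoms of a special Gabor frame and keeps some of them. It depends on a lattice, on redundancy two, and on the symmetry of the window.

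Both questions ask whether a given frame contains a Riesz basis, and in both the frame is \emph{real} and \emph{localized}. We show that in dimension at most two these properties suffice.

\head{Real localized frames.}
Let $X$ be a countable set of \emph{sites}. Every site has a position in $\R^2$, which we denote by the same letter. Several sites may share a position, but the number of sites in a unit square is assumed to be bounded. We call a matrix $A=(A_{xy})_{x,y\in X}$ \emph{localized} if
\begin{equation}\label{eq:loc}
|A_{xy}|\le C(1+|x-y|)^{-15}\qquad\text{for all }x,y\in X .
\end{equation}
A frame $\{f_x\}_{x\in X}$ for a real or complex Hilbert space is a \emph{real localized frame} if its Gram matrix is real and localized. Frames indexed by points of a line are a special case.

\head{Results.}
The main theorem is the following.

\begin{theorem}[Riesz bases in real frames]\label{t:main}
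Every real localized frame $\{f_x\}_{x\in X}$ contains a Riesz basis $\{f_x\}_{x\in\Lambda}$. If $\{f_x\}_{x\in\Lambda_0}$ is a Riesz sequence, then $\Lambda$ can be chosen to contain $\Lambda_0$.
\end{theorem}

Neither hypothesis can be omitted. A Gabor frame with a Schwartz window is localized in the time-frequency plane, and it contains no Riesz basis \cite{AFK,GOR}. Seip \cite{Se} found a set of sampling for the Paley--Wiener space whose reproducing kernels contain no Riesz basis. In his example the Gram matrix is real, but decays only like $|x-y|^{-1}$.

The first consequence is that Wilson Riesz bases require no lattice, no symmetry and no particular redundancy. For $\gamma=(x,\omega)\in\R^2$ we write $g_\gamma(t)=e^{2\pi i\omega t}g(t-x)$.

\begin{theorem}[Wilson bases from arbitrary Gabor frames]\label{t:wilson}
Let $g\in\mathcal S(\R)$, and let $\Gamma\subseteq\R^2$ be any set such that $\{g_\gamma\}_{\gamma\in\Gamma}$ is a frame for $L^2(\R)$. Then there are $\Gamma_1,\Gamma_2\subseteq\Gamma$ such that
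\[
\{\Rp g_\gamma\}_{\gamma\in\Gamma_1}\cup\{\Ip g_\gamma\}_{\gamma\in\Gamma_2}
\]
is a Riesz basis for $L^2(\R)$.
\end{theorem}

For real $g$ the basis elements are $g(t-x)\cos2\pi\omega t$ and $g(t-x)\sin2\pi\omega t$, as in \eqref{eq:wilson}.

The second consequence concerns a reproducing kernel Hilbert space $\mathcal K\subseteq L^2(\R^d)$. A set $\Lambda$ is a set of \emph{sampling} if $\sum_{\lambda\in\Lambda}|f(\lambda)|^2\asymp\|f\|_2^2$ on $\mathcal K$. It is \emph{complete interpolating} if $f\mapsto f|_\Lambda$ is an isomorphism from $\mathcal K$ onto $\ell^2(\Lambda)$. It is \emph{relatively separated} if it has boundedly many points in each unit cube.

\begin{theorem}[Sampling at the critical density]\label{t:samp}
Let $d\le2$, and assume that the reproducing kernel of $\mathcal K\subseteq L^2(\R^d)$ is real and satisfies $|k(x,y)|\le C(1+|x-y|)^{-15}$. Then every relatively separated set of sampling contains a complete interpolating set $\Lambda$. There are $s_\lambda\in\mathcal K$ with $s_\lambda(\lambda')=\delta_{\lambda\lambda'}$ and $|s_\lambda(x)|\le C'(1+|x-\lambda|)^{-15}$ such that
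\begin{equation}\label{eq:shannon}
f=\sum_{\lambda\in\Lambda}f(\lambda)s_\lambda\qquad\text{for all }f\in\mathcal K ,
\end{equation}
and every cube $I$ of side $r\ge1$ satisfies
\begin{equation}\label{eq:count}
\Big|\#(\Lambda\cap I)-\int_Ik(x,x)\,dx\Big|\le C'r^{d-1}.
\end{equation}
If $k$ is uniformly continuous, then every sufficiently fine grid $\alpha\Z^d$ contains such a set.
\end{theorem}

In particular, for continuous windows with this decay the bound $1+\overline b$ of \cite{AG} is attained for every bounded sequence $b$. The same holds for images of variable bandwidth; see Example~\ref{ex}.

\head{Related results in the literature.}
Necessary density conditions for general reproducing kernel Hilbert spaces were proved in \cite{FGHKR}. Balan and Landau \cite{BL} asked whether the redundancy of a frame can be reduced to $1$ or to $1+\varepsilon$ by removing elements. Redundancy $1+\varepsilon$ was achieved for localized frames by Balan, Casazza and Landau \cite{BCL}. Bownik and van Velthoven \cite{BV1,BV2} constructed frames and Riesz sequences within $\varepsilon$ of the critical density under very weak assumptions. These theorems cover Gabor frames, and so they cannot hold with $\varepsilon=0$. Results at the critical density have relied on special structure, for instance that of splines \cite{De}, of the Gaussian shift-invariant space \cite{BBG}, or of finite unions of frequency bands \cite{KN}.

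Wilson bases have been constructed with Gaussian windows \cite{CM}, for general lattices of redundancy two \cite{KS}, and in higher dimensions \cite{BJLO}. The problem of other redundancies is discussed in \cite{BO} for orthonormal bases. Theorem~\ref{t:wilson} gives Riesz bases, in general not orthonormal ones.

If $f_x$ is the column of a projection at $x$, then Theorem~\ref{t:main} produces a localized Wannier basis that consists of columns. Such selections are used numerically in \cite{DLY}. For the existence of Wannier bases see \cite{Pa} in the periodic case and \cite{LSW} for non-periodic systems under an additional gap hypothesis.

\head{Method of proof.}
We attach to the frame a projection $P$ and the energy $\sum P_{xy}^2|x-y|^2$. Deciding which elements to keep in some region replaces $P$ by a Schur complement. In the plane the energy per unit area is invariant under dilations. We show that for real $P$ suitable decisions lower it by a fixed amount, however many sites lie within the range of $P$. After finitely many rounds the energy is small, and the remaining decisions can then be made all at once.

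Several ingredients are borrowed. The decisions are drawn from determinantal measures \cite{Ly}, whose conditional kernels are known to form a martingale \cite{BQS}. The thinning procedure in Section~\ref{s:energy} adapts the edge splitting of Li and Schild \cite{LS}. The use of linear statistics with small fluctuations comes from the rigidity theory of Ghosh and Peres \cite{GP}. Up to normalization, the energy is the gauge-invariant spread of Marzari and Vanderbilt \cite{MV}. Its decrease is analogous to the weak localization that physicists predict for monitored free fermions \cite{FPBN,PPGM}.

\head{Outlook.}
The exponent $15$ is an artifact of the proof, and we have not tried to optimize it. The argument gives no useful numerical bounds for the Riesz constants. We do not know whether Theorem~\ref{t:main} holds in dimension three.

In Section~\ref{s:prel} we reduce the problem to projections and collect the probabilistic tools. Section~\ref{s:energy} proves that the energy decreases. Section~\ref{s:small} treats small energy and completes the proof of Theorem~\ref{t:main}. Theorems~\ref{t:wilson} and~\ref{t:samp} are derived in Section~\ref{s:appl}.

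\section{Preliminaries}\label{s:prel}
From now on a \emph{projection} is an orthogonal projection on $\ell^2(X)$ with real entries. We write $e_x$ for the unit vectors and $\chi_W$ for the diagonal projection onto $\ell^2(W)$. Submatrices are denoted by $A_{UW}$ and $A_W=A_{WW}$. We use Jaffard's theorem \cite{Ja}: the localized matrices form a Banach algebra of bounded operators, and if a localized matrix is invertible on $\ell^2(X)$, then its inverse is localized.

We call $\Lambda\subseteq X$ a \emph{basis set} for a projection $P$ if $P-\chi_{X\setminus\Lambda}$ is invertible on $\ell^2(X)$.

\begin{lemma}\label{l:frame}
Let $\{f_x\}$ be a real localized frame, and let $P$ be the projection onto the range $V$ of the analysis operator $f\mapsto(\langle f,f_x\rangle)_x$. Then $P$ is localized. If $\Lambda$ is a basis set for $P$, then $\{f_x\}_{x\in\Lambda}$ is a Riesz basis. If $\{f_x\}_{x\in\Lambda_0}$ is a Riesz sequence, then $P_{\Lambda_0}$ is invertible.
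\end{lemma}

\begin{proof}
The Gram matrix $\Theta$ satisfies $aP\le\Theta\le bP$ with the frame bounds $a,b$. This gives the last assertion. It also shows that $P$ is the integral of the resolvent of $\Theta$ around $[a,b]$, so $P$ is real and localized. The operator
\[
P-\chi_{X\setminus\Lambda}=\chi_\Lambda P-\chi_{X\setminus\Lambda}(I-P)
\]
maps $V$ into $\ell^2(\Lambda)$ and $V^\perp$ into $\ell^2(X\setminus\Lambda)$. If it is invertible, then restriction to $\Lambda$ is an isomorphism from $V$ onto $\ell^2(\Lambda)$. This is the Riesz basis property.
\end{proof}

Let $\sigma\subseteq W\subseteq X$ and $U=X\setminus W$. We call $\sigma\subseteq W$ \emph{admissible} if $H_W(\sigma)=P_W-\chi_{W\setminus\sigma}$ is invertible, and we then define on $\ell^2(W)\oplus\ell^2(U)$
\begin{equation}\label{eq:schur}
P^\sigma=\chi_\sigma\oplus\big(P_U-P_{UW}H_W(\sigma)^{-1}P_{WU}\big).
\end{equation}

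\begin{lemma}\label{l:schur}
If $P$ is a localized projection, then so is $P^\sigma$. Every basis set $\Lambda$ for $P^\sigma$ satisfies $\Lambda\cap W=\sigma$ and is a basis set for $P$.
\end{lemma}

\begin{proof}
Put $K=P_W$, $H=H_W(\sigma)$ and $P'=(P^\sigma)_U$. The three block equations of $P^2=P$ give
\[
P'^2-P'=P_{UW}H^{-1}\big((K-H)-(K-H)^2\big)H^{-1}P_{WU}.
\]
This vanishes because $K-H=\chi_{W\setminus\sigma}$. Localization follows from Jaffard's theorem. If $P^\sigma-\chi_{X\setminus\Lambda}$ is invertible, then its diagonal block on $W$ shows that $\Lambda\cap W=\sigma$. Its block on $U$ is the Schur complement of $H$ in $P-\chi_{X\setminus\Lambda}$, so the latter operator is invertible.
\end{proof}

\head{Determinantal measures.}
We recall some facts from \cite{Ly}. For a real symmetric matrix $0\le K\le I$ there is a unique probability measure $\mu_K$ on the subsets $\Lambda$ of $X$ such that $\mu_K(T\subseteq\Lambda)=\det K_T$ for all finite $T$. We write $\xi_T$ for the indicator of $\{T\subseteq\Lambda\}$, and $\E_K,\Var_K,\Cov_K$ for moments under $\mu_K$. For finite $W$,
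\begin{equation}\label{eq:marg}
p_W(\sigma):=\mu_K(\Lambda\cap W=\sigma)=(-1)^{\#(W\setminus\sigma)}\det(K_W-\chi_{W\setminus\sigma}).
\end{equation}
Let now $K=P$ be a projection. Then $\sigma=\Lambda\cap W$ is almost surely admissible, and the conditional law of $\Lambda$ given $\sigma$ is $\mu_{P^\sigma}$. For a real, finitely supported $\phi$, the linear statistic $N(\phi)=\sum_{x\in\Lambda}\phi(x)$ has variance
\begin{equation}\label{eq:var}
\Var_PN(\phi)=\frac12\sum_{x,y}P_{xy}^2(\phi(x)-\phi(y))^2=\|(I-P)\phi P\|_{\HS}^2 .
\end{equation}
If $X$ is finite and the columns of a matrix $A$ form a basis for the range of $P$, then $\mu_P(\{\Lambda\})$ is proportional to the square of the maximal minor of $A$ with rows $\Lambda$. In particular $\#\Lambda$ is constant.

To pass to finite sets we use a dilation. For finite $W$, let $W'$ be a copy of $W$ and put
\begin{equation}\label{eq:dil}
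\widetilde P=\begin{pmatrix}P_W&(P_W-P_W^2)^{1/2}\\(P_W-P_W^2)^{1/2}&I-P_W\end{pmatrix}\quad\text{on }\ell^2(W)\oplus\ell^2(W').
\end{equation}
This is a projection, and $\Lambda\cap W$ has the same law under $\mu_P$ and $\mu_{\widetilde P}$. Moreover,
\begin{equation}\label{eq:dil2}
\|\chi_{W'}\widetilde Pg\|=\|\chi_{X\setminus W}Pg\|\qquad\text{for }g\in\ell^2(W).
\end{equation}

\begin{lemma}\label{l:inverse}
Let $0\le K\le I$ be a real symmetric matrix on a finite set $W$. Let $\sigma$ have law $\mu_K$, and put $G=(K-\chi_{W\setminus\sigma})^{-1}$. Then $\E_K\|G\|_{\HS}\le4\,\#W$. If $K$ is a projection, then
\begin{equation}\label{eq:swap}
G_{zz}^2=1,\qquad G_{yz}^2=\frac{p_W(\sigma\triangle\{y,z\})}{p_W(\sigma)}\quad\text{for }y\ne z .
\end{equation}
\end{lemma}

\begin{proof}
By Jacobi's identity for complementary minors and \eqref{eq:marg},
\begin{equation}\label{eq:jacobi}
\det G_T=(-1)^{\#(T\setminus\sigma)}\,p_{W\setminus T}(\sigma\setminus T)/p_W(\sigma).
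\end{equation}
Hence $\E_K|\det G_T|\le2^{\#T}$. Since $G_{yz}^2=G_{yy}G_{zz}-\det G_{\{y,z\}}$, we have
\[
\|G\|_{\HS}\le\sum_y|G_{yy}|+\Big(\sum_{y\ne z}|\det G_{\{y,z\}}|\Big)^{1/2},
\]
and the first claim follows. If $K$ is a projection, then $\#\sigma$ is constant. In this case \eqref{eq:jacobi} gives $G_{zz}=\pm1$ and $\det G_{\{y,z\}}=G_{yy}G_{zz}\big(1+p_W(\sigma\triangle\{y,z\})/p_W(\sigma)\big)$, which implies \eqref{eq:swap}.
\end{proof}

\begin{lemma}\label{l:exp}
For every projection $P$ and every real, finitely supported $\phi$,
\[
\log\E_P\,e^{N(\phi)-\E_PN(\phi)}\le\sum_{x,y}P_{xy}^2\big(\cosh(\phi(x)-\phi(y))-1\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:dil2}, neither side changes if we pass to the dilation with $W=\supp\phi$ and set $\phi=0$ on $W'$. So let $X$ be finite, and put $F(t)=\log\E_Pe^{tN(\phi)}$. The normalization of $e^{tN(\phi)}\mu_P$ is $\mu_{P_t}$, where $P_t$ projects onto the range of the idempotent $J=e^{t\phi/2}Pe^{-t\phi/2}$. Since $JP_t=P_t$ and $(I-P_t)J=0$, formula \eqref{eq:var} gives
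\[
F''(t)=\|(I-P_t)(\phi J-J\phi)P_t\|_{\HS}^2\le\sum_{x,y}P_{xy}^2(\phi(x)-\phi(y))^2\cosh\big(t(\phi(x)-\phi(y))\big).
\]
Integrating twice proves the lemma.
\end{proof}

\head{Moves.}
We also need partial decisions at a single site. Let $Q$ be a localized projection with $0<p=Q_{xx}<1$. Write $Qe_x=pe_x+\sqrt{p(1-p)}\,v$, so that $\|v\|=1$ and $v_x=0$. For $0\le q\le1$ put
\begin{equation}\label{eq:move}
u_q=\sqrt q\,e_x+\sqrt{1-q}\,v,\qquad Q^\circ=Q-u_pu_p^T,\qquad Q(q)=Q^\circ+u_qu_q^T .
\end{equation}
Since $u_p=Qe_x/\sqrt p$, the matrix $Q^\circ$ is a projection that annihilates $e_x$ and $v$. Thus $Q(q)$ is a localized projection. We say that it arises from $Q=Q(p)$ by a \emph{move} at $x$. The endpoints $Q(1)$ and $Q(0)$ are the two projections \eqref{eq:schur} for $W=\{x\}$.

Every minor $\det Q(q)_T$ is affine in $q$. Indeed, for $x\notin T$ the matrix changes by a multiple of $vv^T$, and for $x\in T$ the minor equals $q\det Q^\circ_{T\setminus\{x\}}$. Therefore
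\begin{equation}\label{eq:mix}
\mu_{Q(q)}=q\mu_{Q(1)}+(1-q)\mu_{Q(0)} .
\end{equation}
In particular, $\Cov_Q(\xi_x,\xi_T)=p(1-p)\frac{d}{dq}\det Q(q)_T$. Computing $p(1-p)Q'(p)$ from \eqref{eq:move}, we obtain
\begin{equation}\label{eq:cov}
2\Cov_Q(\xi_x,\xi_T)=\frac{d}{dt}\Big|_{t=0}\det\big(Q+t(\chi_xQ+Q\chi_x-2Q\chi_xQ)\big)_T .
\end{equation}
If $Q_{xx}\in\{0,1\}$, both sides of \eqref{eq:cov} vanish.

Fix $P$ and a finite set $W$. Let $\mathcal R$ be the set of projections that arise from $P$ by finitely many moves at sites of $W$. We call a function on $\mathcal R$ \emph{affine} if it is affine in $q$ along every such move.

\begin{lemma}\label{l:affine}
Let $Q\in\mathcal R$. Then $Q^\sigma=P^\sigma$ whenever $\mu_Q(\Lambda\cap W=\sigma)>0$. Every affine function $\Phi$ satisfies $\Phi(Q)=\E_Q\Phi(P^{\Lambda\cap W})$, and is therefore bounded on $\mathcal R$.
\end{lemma}

\begin{proof}
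It suffices to check the first claim for one move at $x$. By \eqref{eq:mix}, the move creates no new outcomes of positive probability. For such an outcome all principal submatrices of $H_W(\sigma)$ are invertible by \eqref{eq:marg}. The Schur complement can thus be computed one site at a time, in any order. If we eliminate $x$ first, the result does not depend on $q$. For the second claim, condition on the sites of $W$ one after another.
\end{proof}

\section{Decrease of the energy}\label{s:energy}
For a localized projection $P$ we put
\[
m_k(P,x)=\sum_yP_{xy}^2|x-y|^k .
\]
By \eqref{eq:loc} these moments are bounded in $x$ for $0\le k\le20$. The \emph{energy} of $P$ in a set $S\subseteq\R^2$ is $\sum_{x\in S}m_2(P,x)$. We say that $P$ has \emph{energy density at most $E$} if there is $L_0\in\N$ such that every square $L_0(a+[0,1)^2)$, $a\in\Z^2$, has energy at most $EL_0^2$. This property passes to all multiples of $L_0$.

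The total energy is infinite in general. For a finite set $W$ and $U=X\setminus W$ we therefore use the following quantities on $\mathcal R$:
\[
R(Q)=Q-\chi_UP\chi_U,\qquad\cE_k(Q)=\sum_{x,y}R(Q)_{xy}^2|x-y|^k,\qquad\Delta(Q)=\sum_y(Q_{yy}-P_{yy})\,y\in\R^2 .
\]
Here $k=2,3$. The sums converge, because $Q-P$ is a finite sum of matrices $\pm uu^T$ with $u_y=O(|y|^{-15})$.

\begin{lemma}\label{l:drift}
\textup{(i)} The functions $\Delta$ and $\cE_2+2|\Delta|^2$ are affine. So is $\|R(Q)e_x\|^2$ for each $x\in U$.

\textup{(ii)} For a move at $x\in W$ and $\theta=\min\{p,1-p\}$,
\[
\tfrac12\cE_3(Q(p+\theta))+\tfrac12\cE_3(Q(p-\theta))\le\cE_3(Q)+12\,m_2(Q,x)^{3/2}.
\]
\end{lemma}

\begin{proof}
Consider a move at $x\in W$. For $y,z\ne x$, the entry $Q(q)_{yz}$ is affine with slope $-v_yv_z$, and $Q(q)_{xy}^2=q(1-q)v_y^2$. Thus $\Delta$ is affine with slope $-a$, where $a=\sum_yv_y^2(y-x)$. Moreover, $\cE_k(Q(q))$ is a quadratic polynomial in $q$ with leading coefficient
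\[
\sum_{y,z}v_y^2v_z^2\big(|y-z|^k-|y-x|^k-|z-x|^k\big).
\]
For $k=2$ this equals $-2|a|^2$, so $\cE_2+2|\Delta|^2$ is affine. For $k=3$, the triangle and Cauchy--Schwarz inequalities bound it by
\[
6\Big(\sum_yv_y^2|y-x|^2\Big)^{3/2}=6\nu^{-3/2}m_2(Q,x)^{3/2},\qquad\nu=p(1-p).
\]
Since $\theta\le2\nu$ and $\nu\le1/4$, this gives (ii). Finally, for $x\in U$ the expression $\|R(Q)e_x\|^2=Q_{xx}-2\sum_{y\in U}Q_{xy}P_{xy}+\sum_{y\in U}P_{xy}^2$ involves only affine entries of $Q$.
\end{proof}

The next proposition is the core of the paper. It is essential that its constants depend neither on the number of sites per unit square nor on the constant in \eqref{eq:loc}. By a unit square we now mean a square $a+[0,1)^2$ with $a\in\Z^2$.

\begin{proposition}\label{p:local}
For $0<\varepsilon\le M$ there exist $n\in\N$ and $c>0$ with the following property. Let $P$ be a localized projection, and let $W$ be the set of sites in a block $\Omega$ of $n\times n$ unit squares. Assume that
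\[
\sum_{x\in S}\big(m_2(P,x)+m_3(P,x)\big)\le M\quad\text{for every unit square }S,\qquad\sum_{x\in W}m_2(P,x)\ge\varepsilon n^2 .
\]
Then $\E_P\,\cE_2(P^{\Lambda\cap W})\le\cE_2(P)-cn^2$.
\end{proposition}

\begin{proof}
All constants in this proof depend only on $\varepsilon$ and $M$, and $n$ is chosen last. The assumptions give $\cE_2(P)\ge\varepsilon n^2$ and $\cE_2(P)+\cE_3(P)\le2Mn^2$. Write $\sigma=\Lambda\cap W$ and
\[
D=\E_P|\Delta(P^\sigma)|^2 .
\]
By Lemmas~\ref{l:affine} and~\ref{l:drift} we have $\E_P\cE_2(P^\sigma)=\cE_2(P)-2D$. So we must bound $D/n^2$ from below, and we may assume that $D\le\varepsilon n^2/4$.

\head{Step 1. Thinning.}
Call $x\in W$ \emph{live} for $Q$ if $0<Q_{xx}<1$. The other sites of $W$ have no off-diagonal entries, and moves do not affect them. Starting from $Q=P$, we repeat the following operation. Take a live site $x$ with minimal $m_2(Q,x)$. If there is none, or if $m_2(Q,x)\ge1$, we stop. Otherwise we move to $Q(p\pm\theta)$, where $\theta=\min\{p,1-p\}$ and the sign is chosen by a fair coin. We write $\E$ for the expectation over the coins.

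With probability at least $1/2$ the chosen site ceases to be live. From a state with $j$ live sites, the expected number of further operations is thus at most $2j$. Let $\Pi$ be the final projection and $Y$ its set of live sites. From now on $m_k(x)$ means $m_k(\Pi,x)$. By construction,
\begin{equation}\label{eq:live}
m_2(x)\ge1\quad\text{for }x\in Y,\qquad\#Y\le\cE_2(\Pi).
\end{equation}
Affine functions are bounded martingales, so they satisfy $\E\Phi(\Pi)=\Phi(P)$. In particular $\E\mu_\Pi=\mu_P$. Together with $\Delta(\Pi)=\E_\Pi\Delta(P^\sigma)$ this gives
\begin{equation}\label{eq:total}
D=\E|\Delta(\Pi)|^2+\E\Var_\Pi\Delta(P^\sigma),
\end{equation}
where the variance of a vector is the sum of the variances of its components. Since $\E\cE_2(\Pi)=\cE_2(P)-2\E|\Delta(\Pi)|^2$, we obtain
\begin{equation}\label{eq:E2}
\varepsilon n^2/2\le\E\cE_2(\Pi)\le2Mn^2 .
\end{equation}

Next we bound $\cE_3(\Pi)$. Let $0<t<1$, and consider the first operation at which the chosen site has $m_2(Q,x)>t$. At that moment there are at most $\cE_2(Q)/t$ live sites. Since $\cE_2$ is a nonnegative supermartingale, the expected number of operations with $m_2(Q,x)>t$ is at most $2\cE_2(P)/t$. Lemma~\ref{l:drift}(ii) and Fatou's lemma now yield
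\begin{equation}\label{eq:E3}
\E\cE_3(\Pi)\le\cE_3(P)+12\int_0^1\frac32t^{1/2}\,\frac{2\cE_2(P)}{t}\,dt\le Cn^2 .
\end{equation}

\head{Step 2. The energy does not concentrate.}
For a unit square $S$ put
\[
h_S=\sum_{x\in S}\sum_y\Pi_{xy}^2\min\{1,|x-y|^2\}.
\]
We claim that
\begin{equation}\label{eq:h}
\E h_S^2\le C .
\end{equation}
Let $a$ be a corner of $S$, and define
\[
\phi_0(x)=(1-\dist(x,S))_+,\qquad(\phi_1(x),\phi_2(x))=\min\{1,(2-\dist(x,S))_+\}\,(x-a).
\]
For $x\in S$ and all $y$ we have $\sum_i(\phi_i(x)-\phi_i(y))^2\ge\min\{1,|x-y|^2\}$. Hence $h_S\le2\sum_i\Var_\Pi N(\phi_i)$ by \eqref{eq:var}. Jensen's inequality and $\E\mu_\Pi=\mu_P$ give
\[
\E h_S^2\le12\sum_i\E_P\big(N(\phi_i)-\E_PN(\phi_i)\big)^4 .
\]
The $\phi_i$ are bounded, Lipschitz, and vanish outside $25$ unit squares. Lemma~\ref{l:exp} for $\pm\phi_i$ therefore bounds the right-hand side in terms of $M$.

\head{Step 3. The live sites carry energy.}
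We will use the inequality
\begin{equation}\label{eq:split}
r^2\le\rho^2\min\{1,r^2\}+r^3/\rho\qquad(r\ge0,\ \rho\ge1)
\end{equation}
to estimate the rows $x\in U$ of $R=R(\Pi)$. Those within distance $\sqrt n$ of $\Omega$ lie in $O(n^{3/2})$ unit squares, and for them we use $R_{xy}^2\le2\Pi_{xy}^2+2P_{xy}^2$ and \eqref{eq:h}. For the other rows, Lemma~\ref{l:drift}(i) gives
\[
\E\sum_{\dist(x,\Omega)>\sqrt n}\|Re_x\|^2=\sum_{\dist(x,\Omega)>\sqrt n}\ \sum_{y\in W}P_{xy}^2\le Mn .
\]
With $\rho=n^{1/6}$ in \eqref{eq:split}, we conclude from \eqref{eq:E3} that
\[
\E\sum_{x\in U}\sum_yR_{xy}^2|x-y|^2\le C\rho^2n^{3/2}+Cn^2/\rho\le Cn^{11/6}.
\]
By \eqref{eq:E2} it follows that, for large $n$,
\begin{equation}\label{eq:inY}
\E\sum_{x\in Y}m_2(x)\ge\varepsilon n^2/4 .
\end{equation}

\head{Step 4. Small entries are negligible.}
Let $\rho\ge2$ be a new parameter, and let $n\ge\rho^4$. We write $x\sim_\rho y$ if $x,y\in Y$ and either $x=y$ or $|\Pi_{xy}|\ge\rho^{-4}$. For $x\in Y$ let $\zeta_x^2$ be the sum of $\Pi_{xy}^2$ over all $y\in X$ with $y\not\sim_\rho x$, and put $Z_\rho=\sum_{x\in Y}\zeta_x^2$. We claim that
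\begin{equation}\label{eq:Z}
\E Z_\rho\le Cn^2/\rho ,
\end{equation}
with $C$ independent of $\rho$.

Call $x\in Y$ \emph{tame} if $m_3(x)\le\rho/2$. At most $2\cE_3(\Pi)/\rho$ live sites are not tame. By \eqref{eq:live} and \eqref{eq:split}, a unit square $S$ contains at most $2\rho^2h_S$ tame sites. Every row of $\Pi$ has norm at most $1$. The nonzero terms of $Z_\rho$ fall into four classes.
\begin{itemize}
\item Pairs with $|x-y|>\rho$ contribute at most $\cE_3(\Pi)/\rho^3$.
\item Pairs containing a live site that is not tame contribute at most $4\cE_3(\Pi)/\rho$.
\item Pairs with $x$ tame, $y\in U$ and $|x-y|\le\rho$ contribute at most the number of tame sites within distance $\rho$ of $\partial\Omega$. Its expectation is at most $C\rho^3n$.
\item Pairs of tame sites with $|x-y|\le\rho$ contribute at most $\rho^{-8}$ each. By \eqref{eq:h}, their expected number is at most $C\rho^6n^2$.
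\end{itemize}
Together with \eqref{eq:E3} this proves \eqref{eq:Z}.

We apply \eqref{eq:Z} twice, first with a value $\rho_0$. Put $F_{xy}=|\Pi_{xy}|$ if $x\ne y$ and $x\sim_{\rho_0}y$, and $F_{xy}=0$ otherwise. The row sums of $F$ are at most $\rho_0^4$, so $\|F\|\le\rho_0^4$. Splitting at the distance $\rho_0^{1/3}$ gives
\[
\sum_{x\in Y}m_2(x)\le\rho_0^{1/3}\sum_{x,y}F_{xy}^2|x-y|+\rho_0^{2/3}Z_{\rho_0}+\rho_0^{-1/3}\cE_3(\Pi).
\]
The last two terms have expectation at most $Cn^2\rho_0^{-1/3}$. By \eqref{eq:inY} we can fix $\rho_0$ and $c_1>0$ such that
\begin{equation}\label{eq:F}
\E\sum_{x,y}F_{xy}^2|x-y|\ge c_1n^2 .
\end{equation}

Now define matrices with entries in $\R^2$ by $A_{yx}=(y-x)\Pi_{yx}$ and $B=(I-2\Pi)A$. Explicitly,
\begin{equation}\label{eq:B}
B_{xy}=B_{yx}=(x+y)\Pi_{xy}-2\sum_zz\,\Pi_{xz}\Pi_{zy}.
\end{equation}
Since $I-2\Pi$ is an orthogonal involution, we have $A=(I-2\Pi)B$ and $\sum_z|B_{zx}|^2=m_2(x)$. Let $\rho\ge\rho_0$, and let $\sim$ and $\zeta$ refer to $\rho$. For $x,y\in Y$ we obtain
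\[
|x-y|\,|\Pi_{xy}|\le3\sum_{z\sim y}|B_{zx}|+2\zeta_y\,m_2(x)^{1/2}.
\]
We multiply by $F_{xy}$ and sum over $x,y$:
\[
\sum_{x,y}F_{xy}^2|x-y|\le3\sum_{x\sim y\sim z}|B_{xz}|+2\rho_0^4\big(Z_\rho\,\cE_2(\Pi)\big)^{1/2}.
\]
By \eqref{eq:E2} and \eqref{eq:Z}, we can fix $\rho$ so large that the last term has expectation at most $c_1n^2/2$. Then \eqref{eq:F} gives
\begin{equation}\label{eq:sumB}
\E\sum_{x\sim y\sim z}|B_{xz}|\ge c_1n^2/6 .
\end{equation}
From now on $\rho$ is a constant. We fix $n\ge\rho^4$ so large that \eqref{eq:inY} holds.

\head{Step 5. Minors of order at most three determine $B$.}
For $T\subseteq W$ put $\gamma(T)=2\Cov_\Pi(\Delta(P^\sigma),\xi_T)\in\R^2$. By Lemma~\ref{l:affine}, $P^\sigma_{yy}=\Pi^\sigma_{yy}$ is the conditional expectation of $\xi_y$ given $\sigma$ under $\mu_\Pi$. Hence \eqref{eq:cov} and \eqref{eq:B} yield
\[
\gamma(T)=2\sum_yy\,\Cov_\Pi(\xi_y,\xi_T)=\frac{d}{dt}\Big|_{t=0}\det(\Pi+tB)_T ,
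\]
where the derivative is taken for each component of $B$. Let $x\sim y\sim z$ and $\delta=\max_{T\subseteq\{x,y,z\}}|\gamma(T)|$. We claim that
\begin{equation}\label{eq:real}
|B_{xz}|\le C\delta .
\end{equation}
Since $\Pi$ and $B$ are \emph{real}, we have
\begin{equation}\label{eq:two}
\gamma(\{u\})=B_{uu},\qquad\gamma(\{u,w\})=B_{uu}\Pi_{ww}+\Pi_{uu}B_{ww}-2\Pi_{uw}B_{uw}\quad(u\neq w).
\end{equation}
Thus $|B_{uu}|\le\delta$ and $|\Pi_{uw}B_{uw}|\le2\delta$ for all $u,w\in\{x,y,z\}$. In particular $|B_{xy}|,|B_{yz}|\le2\rho^4\delta$. This proves \eqref{eq:real} unless the three sites are distinct. In that case we differentiate
\[
\det\Pi_{\{x,y,z\}}=2\Pi_{xy}\Pi_{yz}\Pi_{xz}+\Pi_{xx}\Pi_{yy}\Pi_{zz}-\Pi_{xx}\Pi_{yz}^2-\Pi_{yy}\Pi_{xz}^2-\Pi_{zz}\Pi_{xy}^2
\]
in the direction $B$. All resulting terms except $2\Pi_{xy}\Pi_{yz}B_{xz}$ are already bounded by $C\delta$. Since $|\Pi_{xy}\Pi_{yz}|\ge\rho^{-8}$, we obtain \eqref{eq:real}.

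\head{Step 6. Summation.}
Let $\mathcal T$ consist of the nonempty subsets of all $\{x,y,z\}$ with $x\sim y\sim z$. Each site is related to at most $1+\rho^8$ sites, so it lies in at most $C$ members of $\mathcal T$. By \eqref{eq:live} and \eqref{eq:E2} we have $\E\#\mathcal T\le Cn^2$. By \eqref{eq:sumB} and \eqref{eq:real} we have $\E\sum_{T\in\mathcal T}|\gamma(T)|\ge c_2n^2$. The Cauchy--Schwarz inequality gives
\[
\E\sum_{T\in\mathcal T}|\gamma(T)|^2\ge c_3n^2 .
\]
If $T,T'\in\mathcal T$ are disjoint, then every term of $\det\Pi_{T\cup T'}-\det\Pi_T\det\Pi_{T'}$ contains at least two entries that connect $T$ and $T'$. Therefore
\[
|\Cov_\Pi(\xi_T,\xi_{T'})|\le C\sum_{x\in T,\,y\in T'}\Pi_{xy}^2 .
\]
Each $T$ meets only boundedly many $T'$. So the covariance matrix of $(\xi_T)_{T\in\mathcal T}$ has bounded row sums, and the centered variables $\xi_T-\E_\Pi\xi_T$ form a Bessel sequence in $L^2(\mu_\Pi)$ with bound $C$. This means that $\sum_{T\in\mathcal T}|\gamma(T)|^2\le C\Var_\Pi\Delta(P^\sigma)$. By \eqref{eq:total} we conclude that $D\ge c_4n^2$.
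\end{proof}

\begin{remark}
The distinction between real and complex frames enters in \eqref{eq:two}. For a complex projection the last term becomes $-2\Rp(\overline{\Pi_{uw}}B_{uw})$, which may vanish although $\Pi_{uw}$ and $B_{uw}$ are both large.
\end{remark}

We now apply Proposition~\ref{p:local} in infinitely many separated blocks.

\begin{theorem}\label{t:decrease}
For $0<E_0\le E_1$ there is $\kappa>0$ with the following property. If a localized projection $P$ has energy density at most $E\in[E_0,E_1]$, then there are sets $\sigma\subseteq W\subseteq X$, with $\sigma$ admissible, such that $P^\sigma$ has energy density at most $E-\kappa$.
\end{theorem}

\begin{proof}
Take $n$ and $c$ from Proposition~\ref{p:local} for $\varepsilon=E_0/2$ and $M=E_1+1$. Let $L$ be a large multiple of $L_0$, and put $\ell=nL$. Constants $C$ may now depend on $P$ and $X$, but not on $L$. We tile the plane by grid squares $S_j$ of side $3\ell$, and denote by $\Omega_j$ the central square of side $\ell$.

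\head{Step 1. One block.}
If the energy in $\Omega_j$ is less than $\varepsilon\ell^2$, then the energy in $S_j$ is at most $(9E-\varepsilon)\ell^2$. In this case we put $W_j=\sigma_j=\emptyset$.

Otherwise let $W_j$ be the set of sites in $\Omega_j$, and define $U$, $R$ and $\cE_2$ with respect to $W_j$. Divide all positions by $L$. Then the sum of $m_2$ over a unit square is at most $E$, and the sum of $m_3$ is at most $C/L\le1$. Proposition~\ref{p:local} applies. In the original units it says that $\E_P\cE_2(P^\sigma)\le\cE_2(P)-c\ell^2$ for $\sigma=\Lambda\cap W_j$. Since $\cE_2\ge0$ and $\cE_2(P)\le2M\ell^2$, the inequality
\begin{equation}\label{eq:gain}
\cE_2(P^\sigma)\le\cE_2(P)-c\ell^2/2
\end{equation}
holds with probability at least $c/(4M)$. Consider also
\[
\Xi(\sigma)=\sum_{x,y\in U}|P_{xy}|\,|R(P^\sigma)_{xy}|\,|x-y|^2\le C\sum_{x\in U}\|R(P^\sigma)e_x\| .
\]
By Lemmas~\ref{l:affine} and~\ref{l:drift}(i), $\E_P\Xi\le C\sum_{x\in U}(\sum_{y\in W_j}P_{xy}^2)^{1/2}\le C\ell$. By Lemma~\ref{l:inverse}, $\E_P\|H_{W_j}(\sigma)^{-1}\|\le C\ell^2$. For large $L$ we can therefore choose $\sigma_j$ that satisfies \eqref{eq:gain} and
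\[
\Xi(\sigma_j)\le\ell^{3/2},\qquad\|H_{W_j}(\sigma_j)^{-1}\|\le\ell^3 .
\]
Writing $P^{\sigma_j}=\chi_UP\chi_U+R(P^{\sigma_j})$ and expanding the square, we find
\[
\sum_{x\in S_j}\big(m_2(P^{\sigma_j},x)-m_2(P,x)\big)\le\cE_2(P^{\sigma_j})-\cE_2(P)+2\Xi(\sigma_j)+\sum_{x\notin S_j,\,y\in W_j}P_{xy}^2|x-y|^2 .
\]
The last sum is bounded. With $c'=\min\{c/2,\varepsilon\}$, we have in both cases
\begin{equation}\label{eq:cell}
\sum_{x\in S_j}m_2(P^{\sigma_j},x)\le(9E-c')\ell^2+C\ell^{3/2}.
\end{equation}

\head{Step 2. All blocks.}
Put $W=\bigcup W_j$ and $\sigma=\bigcup\sigma_j$. Then $H_W(\sigma)=H_0+O$, where $H_0=\bigoplus H_{W_j}(\sigma_j)$ and $O$ contains the entries of $P$ between different blocks. We use the submultiplicative norm $\|A\|_*=\sup_x\sum_y|A_{xy}|(1+|x-y|)$, which dominates the operator norm of symmetric matrices. We have $\|H_0^{-1}\|_*\le C\ell^5$ and $\|O\|_*\le C\ell^{-12}$. For large $L$ the Neumann series shows that $\sigma$ is admissible and that
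\[
\|H_W(\sigma)^{-1}-H_0^{-1}\|_*\le C\ell^{-2}.
\]
Every $x\in S_j\setminus W$ has distance at least $\ell$ from $W\setminus W_j$. By \eqref{eq:schur},
\[
\sum_{y\notin W}|P^\sigma_{xy}-P^{\sigma_j}_{xy}|\,|x-y|\le C\ell^{-2}+C\ell^{-12}\ell^5\le C\ell^{-2}.
\]
The off-diagonal entries of $P^\sigma$ vanish in the rows and columns of $W$. Hence $m_2(P^\sigma,x)^{1/2}\le m_2(P^{\sigma_j},x)^{1/2}+C\ell^{-2}$ for all $x\in S_j$. Thus \eqref{eq:cell} also holds for $P^\sigma$, with a larger $C$. For large $L$ this proves the theorem with $\kappa=c'/10$.
\end{proof}

\section{Sufficient condition for a Riesz basis}\label{s:small}
It remains to find a basis set when the energy is small. We construct an approximate inverse of $P-\chi_{X\setminus\Lambda}$ column by column.

\begin{theorem}\label{t:small}
There is an absolute constant $E_*>0$ such that every localized projection with energy density at most $E_*$ has a basis set.
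\end{theorem}

\begin{proof}
Choose $C_0$ such that $\cosh(20\log(1+u))-1\le C_0(u^2+u^{20})$ for $u\ge0$, and put $E_*=(4\pi C_0)^{-1}$. Let $L$ be large. For a site $z$ let $W_z=\{x\in X:|x-z|<L\}$. We call $\Lambda\subseteq X$ \emph{good at $z$} if there is $g_z\in\ell^2(W_z)$ with
\begin{equation}\label{eq:good}
\|g_z\|\le L^3,\qquad\|(P-\chi_{X\setminus\Lambda})g_z-e_z\|\le L^{-2}.
\end{equation}
This property depends only on $\Lambda\cap W_z$. The constants below are independent of $z$ and $L$.

\head{Step 1. A concentrated linear statistic.}
Put $r_x=1+|x-z|$ and $\phi(x)=20\log^+(L/r_x)$. Then $\phi$ vanishes outside $W_z$, and $\phi(z)=20\log L$. If $r_x\le r_y$, then $|\phi(x)-\phi(y)|\le20\log(1+|x-y|/r_x)$. Consequently
\[
\sum_{x,y}P_{xy}^2\big(\cosh(\phi(x)-\phi(y))-1\big)\le2C_0\sum_{x\in W_z}\Big(\frac{m_2(P,x)}{r_x^2}+\frac{m_{20}(P,x)}{r_x^{20}}\Big).
\]
The terms with $m_{20}$ have a bounded sum. We sum the other terms over squares of side $L_0$ and compare with an integral. This gives $\sum_{x\in W_z}m_2(P,x)r_x^{-2}\le2\pi E_*\log L+C$. The right-hand side above is thus at most $\log L+C$. By Lemma~\ref{l:exp} for $\pm\phi$, the event
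\[
\mathcal G=\big\{|N(\phi)-\E_PN(\phi)|<10\log L\big\}
\]
fails with probability at most $CL^{-9}$.

\head{Step 2. A random set is good at $z$.}
Let $\widetilde P$ be the dilation \eqref{eq:dil} for $W=W_z$, and set $\phi=0$ on $W'$. Let $\Lambda\subseteq W\cup W'$ have law $\mu_{\widetilde P}$. Put $\widetilde H=\widetilde P-\chi_{(W\cup W')\setminus\Lambda}$ and $G=\widetilde H^{-1}$.

For $y\in W'$, replacing $\Lambda$ by $\Lambda\triangle\{y,z\}$ changes $N(\phi)$ by $\pm20\log L$. This bijection therefore maps $\mathcal G$ into its complement. By \eqref{eq:swap},
\[
\E_{\widetilde P}\big(1_{\mathcal G}\,\|\chi_{W'}Ge_z\|^2\big)\le\#W\cdot CL^{-9}\le CL^{-7},\qquad\E_{\widetilde P}\|\chi_WGe_z\|^2\le CL^2 .
\]
The vector $g_z=\chi_WGe_z$ satisfies $\widetilde Hg_z-e_z=-\widetilde H\chi_{W'}Ge_z$, and $\|\widetilde H\|\le1$. By \eqref{eq:dil2}, $\|\widetilde Hg_z-e_z\|$ equals the second norm in \eqref{eq:good} for any subset of $X$ with the same trace on $W$. Markov's inequality gives
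\begin{equation}\label{eq:bad}
\mu_P(\Lambda\text{ is not good at }z)\le CL^{-3}.
\end{equation}

\head{Step 3. Some set is good everywhere.}
Let $P'$ arise from $P$ by deleting the entries with $|x-y|>L$. Then $\|P-P'\|\le\eta:=CL^{-13}$. The matrix $K=(P'+2\eta I)/(1+4\eta)$ has spectrum in $(0,1)$, and $\|K-P\|\le C\eta$.

For $0<t\le1$ the matrix $K_t=(1-t)P+tK$ also has spectrum in $(0,1)$. For $\sigma\subseteq W=W_z$, the matrix $H_t=(K_t)_W-\chi_{W\setminus\sigma}$ is then positive definite on $\ell^2(\sigma)$ and negative definite on $\ell^2(W\setminus\sigma)$, and hence invertible. By \eqref{eq:marg}, the probability $p_t(\sigma)=\mu_{K_t}(\Lambda\cap W=\sigma)$ has derivative $p_t(\sigma)\tr(H_t^{-1}(K-P)_W)$. Lemma~\ref{l:inverse} gives
\[
\sum_\sigma|p_1(\sigma)-p_0(\sigma)|\le4\,\#W\,\|(K-P)_W\|_{\HS}\le CL^{-10}.
\]
So \eqref{eq:bad} also holds for $\mu_K$.

Under $\mu_K$, the traces of $\Lambda$ on two sets at distance greater than $L$ are independent. The event of being good at $z$ is therefore independent of the family of corresponding events for $|z'-z|>3L$, and only $CL^2$ sites $z'$ remain. We apply the Lov\'asz local lemma \cite[Chapter~5]{AS}: if each of finitely many events has probability at most $p$ and is mutually independent of all but $m$ of the others, and if $ep(m+1)\le1$, then with positive probability none of them occurs. For large $L$ it follows that, for every finite set of sites, some $\Lambda$ is good at all of them. By compactness of $\{0,1\}^X$, some $\Lambda$ is good at every site.

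\head{Step 4. Invertibility.}
For this $\Lambda$ put $H=P-\chi_{X\setminus\Lambda}$, and let $J$ be the matrix with columns $g_z$. It is bounded, because it has finite range and bounded entries. We split the column $Hg_z-e_z$ of $HJ-I$ at distance $2L$ from $z$. The near parts have norm at most $L^{-2}$, and every site lies in at most $CL^2$ of their supports. They form an operator of norm at most $C/L$. The far parts have entries
\[
|(Pg_z)_y|\le C\|g_z\|_1|y-z|^{-15}\le CL^4|y-z|^{-15},
\]
and by Schur's test they form an operator of norm at most $CL^{-9}$. Thus $\|HJ-I\|<1$ for large $L$. Hence $H$ is surjective, and being self-adjoint, it is invertible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $P$ be as in Lemma~\ref{l:frame}. The choice $\sigma=W=\Lambda_0$, which may be empty, is admissible. The resulting localized projection has energy density at most $E_1$ for some $E_1\ge E_*$. We apply Theorem~\ref{t:decrease} repeatedly with $E_0=E_*$. The number $\kappa$ is the same in every round, although the constant in \eqref{eq:loc} may grow. After finitely many rounds we reach a localized projection with energy density at most $E_*$. It has a basis set $\Lambda$ by Theorem~\ref{t:small}. By Lemma~\ref{l:schur}, $\Lambda$ is a basis set for all earlier projections and contains $\Lambda_0$. Lemma~\ref{l:frame} finishes the proof.
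\end{proof}

\begin{remark}
If all sites lie on a line, then the energy density is arbitrarily small from the start, and Section~\ref{s:energy} is not needed. In dimension three the rescaled energy of a unit cube grows like $L$, so that the proof of Theorem~\ref{t:decrease} breaks down.
\end{remark}

\section{Wilson bases and sampling at the critical density}\label{s:appl}
In each application we only have to exhibit a real localized frame.

\subsection{Wilson bases.}
\begin{proof}[Proof of Theorem~\ref{t:wilson}]
For real $f\in L^2(\R)$ we have
\[
|\langle f,g_\gamma\rangle|^2=\langle f,\Rp g_\gamma\rangle^2+\langle f,\Ip g_\gamma\rangle^2 .
\]
The functions $\Rp g_\gamma$ and $\Ip g_\gamma$, $\gamma\in\Gamma$, thus satisfy the frame inequalities for real $f$. Since they are real, they satisfy them for complex $f$ as well.

For $\gamma=(x,\omega)$ we place both functions at the position $\gamma^+=(x,|\omega|)$. The upper frame bound, tested on time-frequency shifts of $g$, shows that $\Gamma$ is relatively separated. So the number of sites in a unit square is bounded. Put $\bar\gamma=(x,-\omega)$. Then $\overline{g_\gamma}=(\bar g)_{\bar\gamma}$. Since $g,\bar g\in\mathcal S(\R)$, each entry of the Gram matrix is bounded by
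\[
|\langle g_\gamma,g_\beta\rangle|+|\langle g_\gamma,\overline{g_\beta}\rangle|\le C(1+|\gamma-\beta|)^{-15}+C(1+|\gamma-\bar\beta|)^{-15}\le2C(1+|\gamma^+-\beta^+|)^{-15}.
\]
Now Theorem~\ref{t:main} applies.
\end{proof}

\begin{remarks}
(i) The proof uses only the stated decay of the inner products. The atoms $g_\gamma$ may therefore be multiplied by arbitrary phases, and finitely many windows are allowed.

(ii) If $\{f_x\}$ is a complex frame with a localized Gram matrix, then $\{f_x\}\cup\{if_x\}$ is a real localized frame for the inner product $\Rp\langle\cdot,\cdot\rangle$. It thus contains a Riesz basis over $\R$. Every Gabor frame in Theorem~\ref{t:wilson} therefore yields stable and unique expansions with real coefficients.
\end{remarks}

\subsection{Sampling.}
\begin{proof}[Proof of Theorem~\ref{t:samp}]
If $X$ is a relatively separated set of sampling, then $\{k(\cdot,x)\}_{x\in X}$ is a real localized frame with Gram matrix $\Theta=(k(x,y))$. By Theorem~\ref{t:main} it contains a Riesz basis, whose index set $\Lambda$ is complete interpolating. The dual basis is
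\[
s_\lambda=\sum_{\lambda'\in\Lambda}(\Theta_\Lambda^{-1})_{\lambda'\lambda}\,k(\cdot,\lambda').
\]
This gives \eqref{eq:shannon}, and the decay of $s_\lambda$ follows from Jaffard's theorem.

Put $w_\lambda(x)=k(\lambda,x)s_\lambda(x)$. Then $\int w_\lambda=s_\lambda(\lambda)=1$. Applying \eqref{eq:shannon} to $k(\cdot,x)$ gives $\sum_\lambda w_\lambda(x)=k(x,x)$. Hence
\[
\#(\Lambda\cap I)-\int_Ik(x,x)\,dx=\sum_{\lambda\in I}\int_{\R^d\setminus I}w_\lambda-\sum_{\lambda\notin I}\int_Iw_\lambda ,
\]
and the decay of $w_\lambda$ implies \eqref{eq:count}.

Finally, let $k$ be uniformly continuous, and let $[x]$ be the point of $\alpha\Z^d$ with $x\in[x]+[0,\alpha)^d$. On $\mathcal K$, the map $f\mapsto f-f([\,\cdot\,])$ is the integral operator with kernel $k(x,y)-k([x],y)$. As $\alpha\to0$, this kernel tends to zero uniformly and remains dominated by $C(1+|x-y|)^{-15}$. By Schur's test the operator has norm at most $1/2$ for small $\alpha$. Then $\alpha\Z^d$ is a set of sampling.
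\end{proof}

\begin{example}\label{ex}
Let $g$ be real and continuous with $|g(t)|\le C(1+|t|)^{-15}$, and assume that it generates an orthonormal Wilson basis. For bounded $b$, the kernel
\[
k(x,y)=\sum_{n\in\Z}\sum_{l=0}^{b(n)}\psi_{n,l}(x)\psi_{n,l}(y)
\]
of $PW_b^2(g,\R)$ is real and uniformly continuous, and it has the required decay. Each $\psi_{n,l}^2$ has integral $1$ and decays uniformly away from its center. Theorem~\ref{t:samp} therefore provides a complete interpolating set with
\[
\#(\Lambda\cap I)=|I|+\sum_{n/2\in I}b(n)+O(1)
\]
uniformly over all bounded intervals $I$. Its lower Beurling density is exactly $1+\overline b$.

For images, take the closed span in $L^2(\R^2)$ of any family of products $\psi_{n,l}\otimes\psi_{n',l'}$ with bounded $l$ and $l'$. The set of local frequencies may change its size and shape arbitrarily from one position to the next. The kernel again satisfies the hypotheses of Theorem~\ref{t:samp}. Every function in this space is thus reconstructed stably by \eqref{eq:shannon}. Up to an error $O(r)$, the number of samples in a square of side $r\ge1$ equals the number of basis functions centered there.
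\end{example}

\end{document}
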